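\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\cK{\mathcal K}\def\cS{\mathcal S}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\cE{\mathcal E}\def\cB{\mathcal B}\def\cP{\mathcal P}\def\cJ{\mathcal J}
\def\R{\mathbb R}\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}
\def\dive{\operatorname{div}}\def\curl{\operatorname{curl}}\def\supp{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Nonlinear instability of smooth transonic flows in 2-D exterior domains with impermeable boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Irrotational perturbations of size $\ve$ of a gas at rest outside a convex planar obstacle stay small and smooth for a time of order $\ve^{-2}$. Whether a smooth transonic flow past an obstacle is stable in time has been debated since the work of Kuo in 1951. We prove that every such flow past a convex obstacle, with a nondegenerate local supersonic region, is nonlinearly unstable. For generic smooth compactly supported perturbations of size $\ve$, the solution leaves a fixed $C^1$ neighbourhood of the steady flow at a time comparable to $\ln(1/\ve)$. The linearized energy norm grows exponentially, with an explicit lower bound on the rate. Just above the critical Mach number we prove more: within logarithmic time, every perturbation of negative energy either becomes singular or reaches a fixed amplitude in $L^\infty$. The main ingredients are a commuting vector field adapted to the Mach lines, sharp growth rates for the higher order energies, and a multiplier identity for the nonlinear equation.

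\smallskip\noindent\textbf{Keywords.} Transonic flow, exterior domain, Neumann boundary condition, quasilinear wave equation, nonlinear instability
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and remarks}

This paper concerns the long time behaviour of small perturbations of a steady flow around an obstacle. Let $\cK\subset\R^2$ be the exterior of a compact convex obstacle with smooth boundary, and let $n$ be the outer unit normal of $\cK$. The gas is polytropic, with $p(\rho)=\rho^\gamma/\gamma$ and $\gamma>1$.

A \emph{steady flow} is a vector field $v$ on $\overline\cK$, bounded together with all its derivatives, such that
\begin{equation}\label{steady}
\curl v=0,\quad \dive(\rho v)=0,\quad v\cdot n|_{\p\cK}=0,\quad
c^2=\rho^{\gamma-1}=1+\tfrac{\gamma-1}{2}(1-q^2),\quad q=|v|.
\end{equation}
We require $\inf\rho>0$ and $\limsup_{|x|\to\infty}q<1$. Circulation is allowed. In these units the flow is sonic where $q=1$ and supersonic where $q>1$.

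A perturbed potential flow has velocity $\tilde v=v+\nabla\phi$ and density given by
$\tilde\rho^{\gamma-1}=\rho^{\gamma-1}-(\gamma-1)(D\phi+\frac12|\nabla\phi|^2)$, where $D=\p_t+v\cdot\nabla$.
The potential $\phi$ solves the IBVP (initial boundary value problem)
\begin{equation}\label{IBVP}
\left\{\begin{aligned}
&\p_t\tilde\rho+\dive(\tilde\rho\tilde v)=0,&&(t,x)\in[0,\infty)\times\cK,\\
&\p_n\phi=0,&&(t,x)\in[0,\infty)\times\p\cK,\\
&(\phi,\p_t\phi)(0,x)=\ve(\phi_0,\phi_1)(x),&&x\in\cK.
\end{aligned}\right.
\end{equation}
This is a quadratic quasilinear wave equation with the Neumann condition. We take $\phi_0,\phi_1\in C_0^\infty(\cK)$ vanishing near $\p\cK$, so that all compatibility conditions hold. The linearized problem is
\begin{equation}\label{lin}
Lw:=\p_t(\rho c^{-2}Dw)+\dive(\rho c^{-2}v\,Dw-\rho\nabla w)=0,\quad
\p_nw=0,\quad (w,\p_tw)(0)=(\phi_0,\phi_1).
\end{equation}

Set $\cS=\{x\in\overline\cK:q\ge1\}$, and let $\p_\parallel=q^{-1}v\cdot\nabla$ and $\p_\perp=q^{-1}v^\perp\cdot\nabla$. We impose the following conditions.
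\begin{itemize}
\item[(T1)] $v=\nabla\varphi$ for a single-valued function $\varphi$ near $\cS$.
\item[(T2)] $\p_\perp q\ne0$ at every sonic point.
\item[(T3)] The number
$\displaystyle a=\frac{\gamma+1}{2}\max_{\p\cK\cap\{q=1\}}(-\p_\parallel q)$
is defined and positive.
\end{itemize}
Condition (T1) holds if there is no circulation, or if $\cS$ does not surround the obstacle. At a sonic point $\det\nabla v=-(\p_\perp q)^2$, so (T2) says that the hodograph map is nondegenerate there. Condition (T3) says that somewhere on the boundary the gas slows down through the sound speed at a nonzero rate.

For small $\delta>0$, let $T_\ve(\delta)$ be the supremum of the times $T$ such that \eqref{IBVP} has a smooth solution on $[0,T]$ with
\begin{equation}\label{small}
|\p\phi|+|\p^2\phi|\le\delta,\qquad \p=(\p_t,\nabla).
\end{equation}
We call a linear subspace of $C_0^\infty(\cK)^2$ \emph{thin} if it has infinite codimension and is closed for some Sobolev norm. Its complement is open and dense. The main results are as follows.

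\begin{theorem}\label{thm1}
Suppose that a steady flow satisfies {\rm(T1)--(T3)}. Then there are constants $\delta,c_0>0$ and a thin subspace $\cV$ such that, for every $(\phi_0,\phi_1)\notin\cV$ and all sufficiently small $\ve>0$,
\begin{equation}\label{time}
c_0\ln\frac1\ve\le T_\ve(\delta)\le\frac3a\ln\frac1\ve .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Under the same assumptions, let $\lambda<a/2$. The data for which the solution of \eqref{lin} satisfies $\|\p w(t)\|_{L^2(\cK)}=O(e^{\lambda t})$ lie in a thin subspace.
\end{theorem}

The third result needs no bound on $\p^2\phi$. Problem \eqref{IBVP} has the Lagrangian
$\Lambda(x,\p\phi)=p(\tilde\rho)-p(\rho)+\rho D\phi$, and smooth solutions conserve the energy
\begin{equation}\label{energy}
\cE=\int_\cK\Big(\phi_t\frac{\p\Lambda}{\p\phi_t}-\Lambda\Big)dx
=\frac12\int_\cK\rho\Big(\frac{\phi_t^2-(v\cdot\nabla\phi)^2}{c^2}+|\nabla\phi|^2+O(|\p\phi|^3)\Big)dx.
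\end{equation}

Consider a family of steady flows $(\cK_\kappa,v_\kappa)$, $\kappa\ge0$. Assume that it is continuous in $\kappa$, uniformly and with all derivatives, after the domains are identified by diffeomorphisms equal to the identity near infinity. We say that the family \emph{crosses the critical Mach number} if both of the following hold.
\begin{itemize}
\item For $\kappa=0$, the set $\cS$ is a nonempty finite subset of the boundary. At each of its points the curvature is positive and $\p_\parallel^2q<0$.
\item For $\kappa>0$, each of the nearby local maxima of $q|_{\p\cK_\kappa}$ exceeds $1$.
\end{itemize}

\begin{theorem}\label{thm3}
Suppose that a family crosses the critical Mach number, and let $\kappa>0$ be small. Then there are $\delta,C>0$, depending on $\kappa$, with the following property. If a smooth solution of \eqref{IBVP} has $\cE<0$ and satisfies $|\p\phi|\le\delta$ on $[0,T]\times\cK_\kappa$, then
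\[
T\le C\ln(2+|\cE|^{-1}).
\]
\end{theorem}

\begin{remark}
Negative energy occurs for an open cone of data. Take $\phi_1=0$ and $\phi_0=A\cos(\omega\varphi)$, with $A\ne0$ supported in $\{q>1\}$ and $\omega$ large. Then $\cE\approx-\ve^2$ for small $\ve$. By Theorem \ref{thm3}, the solution either becomes singular or reaches the amplitude $\delta$ before time $C\ln(1/\ve)$.
\end{remark}

\begin{remark}\label{sub}
The supersonic region is the cause of the instability. If $\sup q<1$, the quadratic part of \eqref{energy} is coercive, so solutions of \eqref{lin} stay bounded in the energy norm. Commutation with $\p_t$ and elliptic estimates then give $T_\ve(\delta)\ge c_0/\ve$ in the usual way.
\end{remark}

\begin{remark}
We do not prove that a shock forms. Theorem \ref{thm1} bounds the time of exit from a neighbourhood, and Theorem \ref{thm3} gives an alternative. We do not know whether Theorem \ref{thm3} holds for all flows satisfying (T1)--(T3). Neither theorem excludes a nearby flow with weak shocks.
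\end{remark}

\subsection{Applications of main results}

\subsubsection{Application to the 2-D compressible Euler equations}

The pair $(\tilde\rho,\tilde v)$ solves the isentropic Euler equations with $\tilde v\cdot n=0$. It also solves the full Euler equations with constant entropy. The supremum of the left side of \eqref{small} is comparable to the $C^1$ norm of $(\tilde\rho-\rho,\tilde v-v)$. By Lemma \ref{basic} below, the solution continues as long as \eqref{small} holds. Theorem \ref{thm1} therefore gives the following.

\begin{corollary}
A steady flow satisfying {\rm(T1)--(T3)} is an unstable solution of the compressible Euler equations. More precisely, there is $\delta_1>0$ such that, for every $m$, some compactly supported perturbations that are arbitrarily small in $H^m$ reach the size $\delta_1$ in $C^1$.
\end{corollary}

\subsubsection{Application to flows given by the hodograph method}

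Smooth transonic flows past profiles in a uniform stream were constructed by the hodograph method \cite{Lig,Che}, which also underlies the design of shock-free airfoils \cite{BGK}. Here is an elementary family with circulation that satisfies all our hypotheses.

Let $(q,\theta)$ be polar coordinates of the velocity, and put $K=q^2/c^2-1$. The Legendre transform $U$ of the potential satisfies
\[
U_{qq}=K(q^{-1}U_q+q^{-2}U_{\theta\theta}),\qquad x=\nabla_vU.
\]
The solution $U=\theta$ is the circulatory flow. Take $U=\theta+\nu f(q)\cos2\theta$, where $f\sim q^2$ is the regular radial solution and $\nu\ne0$ is small. For some $q_1>1$, the map $v\mapsto x$ is then a diffeomorphism from $\{0<q<q_1\}$ onto an exterior domain.

The stream function is $\Psi_0(q)+\nu\Psi_2(q)\sin2\theta$. Here $\Psi_0'=-\rho/q$, $\Psi_2\approx-q^2$ near $0$, and $(q\Psi_2'/\rho)'=-4K\Psi_2/(q\rho)$. Since $K<0$ for $q<1$, we have $\Psi_2(1)\neq0$. So the streamlines near $q=1$ are strictly convex closed curves, on which $q$ has two equal nondegenerate maxima. Use these streamlines as boundaries, and let the maximum increase through $1$. The resulting family crosses the critical Mach number, and its slightly supercritical members satisfy (T1)--(T3).

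\subsection{Previous results and sketches of proofs}

The known results depend on the steady flow that is perturbed.

\smallskip
$\bullet$ When $v=0$, Hou, Yin and Yuan \cite{HYY} proved existence up to time $\ve^{-2+\eta}$ for every $\eta>0$, and global existence for the Chaplygin gas. Ding, Hou and Yin \cite{DHY} obtained the sharp order $\ve^{-2}$. The present paper asks the same question for a gas moving around the obstacle.

$\bullet$ Subsonic flows exist up to a critical Mach number \cite{Bers1}. Whether smooth flows can be observed beyond it is the transonic controversy, see \cite{Bers2}. Morawetz \cite{Mor} proved that a smooth transonic flow is in general destroyed by a perturbation of the \emph{profile}. That theorem concerns the steady equation. It leaves open the evolution of perturbations around a fixed profile.

$\bullet$ In one-dimensional nozzle models, waves accumulate where the flow decelerates through the sound speed \cite{Kan}; see \cite{Liu} for a rigorous theory of nozzle flows. Kuo \cite{Kuo} argued formally that this makes two-dimensional transonic flows unstable. Nieuwland and Spee \cite{NS} objected that in two dimensions the wave fronts turn and cross the supersonic region.

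$\bullet$ A supersonic region is an ergoregion of the acoustic metric. Friedman \cite{Fri} predicted that an ergoregion without a horizon is unstable. Moschidis \cite{Mos} proved this for a large class of linear wave equations, which includes an acoustic vortex. His theorem gives unbounded solutions, without an exponential rate.

\smallskip
To our knowledge, neither exponential nor nonlinear instability had been proved for transonic flow past a profile. The situation is summarized in the following table.
\begin{center}\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|}\hline
Steady flow & Time for which perturbations stay small & Reference\\\hline
$v=0$ & at least $c_0\ve^{-2}$ & \cite{HYY,DHY}\\\hline
subsonic & at least $c_0\ve^{-1}$ & Remark \ref{sub}\\\hline
transonic & comparable to $\ln(1/\ve)$ for generic data & Theorem \ref{thm1}\\\hline
\end{tabular}
\end{center}

We now describe the proof of Theorem \ref{thm1}. Sound rays with zero time frequency follow the Mach lines. They do turn, but they are reflected by the wall and carried to the downstream sonic point. There their wave number grows like $e^{at}$. This is a blue-shift, as in \cite{Sbi}, and it reverses the red-shift estimate of \cite{DR}. Attractors and escape functions play a similar role for internal waves \cite{CS}.

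We use no eigenfunction and no approximate solution. We commute the equation $k$ times with a vector field that serves as an escape function for these rays. As long as \eqref{small} holds, the energy $E_k$ of order $k$ grows at most like $e^{((2k+1)a+\eta)t}$. For generic data it grows almost that fast. Now $E_k\ls E_0^{1/2}E_{2k}^{1/2}$, so $E_0$ must grow almost like $e^{at}$. This is incompatible with \eqref{small}. Taking $k$ large makes all other rays, and all unstable modes of low frequency, irrelevant.

Theorem \ref{thm3} combines Friedman's negative energy with the multiplier method of Morawetz. We construct a localized functional $J$ with $J'+\cE\gtrsim\|\p\phi\|^2_{L^2}$. The identity for $J'$ contains no second derivatives of $\phi$.

Section \ref{s2} contains basic estimates and the geometry of the rays. Section \ref{s3} gives the growth rates of the higher order energies. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s4}, and Theorem \ref{thm3} in Section \ref{s5}.

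\medskip\noindent\textbf{Notations:}
\begin{itemize}
\item $\|\cdot\|$ is the norm of $L^2(\cK)$. Repeated indices are summed.
\item $G(\tau,\xi)=\rho\big(c^{-2}(\tau+v\cdot\xi)^2-|\xi|^2\big)$, so that $L=\p_\alpha G^{\alpha\beta}\p_\beta$. Also $G_0(\xi)=G(0,\xi)$ and $K=q^2/c^2-1$.
\item $\tilde c,\tilde D,\tilde G,\tilde L$ are formed from $(\tilde\rho,\tilde v)$ as $c,D,G,L$ are formed from $(\rho,v)$.
\item $e[\psi]=\frac12\tilde\rho\big(\tilde c^{-2}(\tilde D\psi)^2+|\nabla\psi|^2\big)\approx|\p\psi|^2$.
\item $\{f,g\}=\nabla_\xi f\cdot\nabla_xg-\nabla_xf\cdot\nabla_\xi g$.
\item The energies are
\[
E_k=\sum_{|\alpha|\le k}\|\p\p^\alpha\phi\|^2,\quad
F_k=E_{k-1}+\sum_{|\alpha|\le k-1}\|\p\p^\alpha\p_t\phi\|^2,\quad
R_k=\int_\cK\big(e[\phi]+e[\p_t^k\phi]\big).
\]
\end{itemize}

\section{Preliminaries}\label{s2}

In Sections \ref{s2} and \ref{s3}, $\phi$ is a smooth solution on $[0,T]$ of one of two problems. Either it solves \eqref{IBVP} and satisfies \eqref{small} with $\delta\le\delta_0$, where $\delta_0$ is small and fixed. Or it solves \eqref{lin}, and then we set $\delta=0$ and drop the tildes. Constants are independent of $\phi$, $T$ and $\delta$. Local existence for \eqref{IBVP} follows from \cite{BdV,Sch} and finite speed of propagation.

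\subsection{Basic energy estimates}

The equation in \eqref{IBVP} has the form
\begin{equation}\label{quasi}
L\phi+(\tilde G-G)^{\alpha\beta}\p^2_{\alpha\beta}\phi=N(x,\p\phi),
\end{equation}
where $N$ is smooth and vanishes to second order at $\p\phi=0$. The differences $\tilde G-G$ and $\tilde v-v$ are $O(\delta)$ in $C^1$, and $\tilde v$ is tangent to $\p\cK$. Multiplying $\tilde L\psi$ by $\chi(x)\tilde D\psi$ and integrating by parts gives
\begin{equation}\label{mult}
\begin{split}
\frac d{dt}\int_\cK\chi e[\psi]
={}&\int_\cK\Big(\chi\tilde D\psi\,\tilde L\psi+\tfrac12\{G,\chi(\tau+v\cdot\xi)\}(\p\psi)-\tfrac12\dive(\chi v)G(\p\psi)\Big)\\
&+\int_{\p\cK}\chi\tilde\rho\,\p_n\psi\,\tilde D\psi+O(\delta\|\p\psi\|^2).
\end{split}
\end{equation}

\begin{lemma}\label{basic}
{\bf (Standard estimates)} Let $k\ge1$.
\begin{itemize}
\item[(i)] $E_k\approx\|\p\phi\|_{H^k}^2$. Hence $E_j\ls E_0^{1-j/k}E_k^{j/k}$ for $0\le j\le k$.
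\item[(ii)] If $Y$ is a product of at most $k$ vector fields with coefficients in $C_b^\infty(\overline\cK)$, then
\[
\|\tilde LY\phi-[L,Y]\phi\|+\sum_{|\alpha|\le k-1}\|\p^\alpha L\phi\|\ls\delta E_k^{1/2}.
\]
\item[(iii)] $E_k(t)\le Ce^{C(t-t_1)}E_k(t_1)$ for $t\ge t_1$.
\item[(iv)] There is $C_0$, independent of $k$, such that $E_0(t)\ls e^{C_0t}E_0(0)$ and $R_k'\le C_0R_k+C\delta E_k$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $W=\p\phi$ satisfies a system $\p_tW=A(x,W)\nabla W+B(x,W)W$. So every derivative of $W$ is a sum of products of spatial derivatives, and (i) follows from the Gagliardo--Nirenberg inequalities.

By \eqref{quasi}, the terms in (ii) are products of at least two spatial derivatives of $W$. Each factor has order at most $k$, and the total order is at most $k+1$. Interpolating between $W^{1,\infty}$ and $H^k$ bounds them by $C\delta E_k^{1/2}$.

For (iii), let $Y$ be a product of at most $k$ of the following fields: $\p_t$; the tangential field of boundary normal coordinates, cut off by a function of the distance to $\p\cK$; and $\p_1,\p_2$, cut off to vanish near $\p\cK$. These fields preserve the Neumann condition. So \eqref{mult} with $\chi=1$ gives $\frac d{dt}\int e[Y\phi]\ls E_k$. The boundary is noncharacteristic, so the equation determines the remaining normal derivatives. Induction on $k$ gives $E_k\approx\sum_Y\int e[Y\phi]$, and (iii) follows.

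For (iv), apply \eqref{mult} with $\chi=1$ to $\phi$ and to $\p_t^k\phi$. Use $\tilde L\phi=O(\delta|\p\phi|)$, part (ii), and $[L,\p_t]=0$.
\end{proof}

The next lemma shows that terms containing a time derivative are of lower order.

\begin{lemma}\label{slow}
{\bf (Estimate of $F_k$)} Let $2\mu\ge C_0+1$, $T\ge1$ and $\eta>0$. If $\delta$ is small in terms of $k,\mu,\eta$, then
\[
\int_0^Te^{-2\mu t}F_k\,dt\le\eta\int_0^Te^{-2\mu t}E_k\,dt+C_\eta R_k(0).
\]
\end{lemma}

\begin{proof}
Divide $[0,T]$ into intervals $\mathcal I$ of length between $1$ and $2$. Extend $\p\phi$ from $\mathcal I\times\cK$ to $\R^3$, separately in $t$ and in $x$. Then use Plancherel's theorem and
\[
(1+|\tau|)(1+|\tau|+|\xi|)^{k-1}\le\eta|\xi|^k+C_\eta(1+|\tau|^k).
\]
After renaming $\eta$, this gives $\int_{\mathcal I}F_k\le\eta\int_{\mathcal I}E_k+C_\eta\int_{\mathcal I}R_k$. Sum with the weight $e^{-2\mu t}$. By Lemma \ref{basic}(iv),
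\[
\int_0^Te^{-2\mu t}R_k\,dt\le R_k(0)+C\delta\int_0^Te^{-2\mu t}E_k\,dt,
\]
and the lemma follows.
\end{proof}

\subsection{Rays with zero time frequency}

Assume (T1)--(T3) until the end of Section \ref{s4}. Fix a bounded neighbourhood $\cN$ of $\cS$ in $\overline\cK$ on which $q>0$ and $v=\nabla\varphi$. Put
\[
H=v\cdot\xi-c|\xi|,\qquad \Sigma=\{(x,\xi):|\xi|=1,\ H=0\},\qquad \dot f=\{H,f\}.
\]
The set $\Sigma$ is compact and lies over $\cS$. The nonzero null covectors of $G_0$ are exactly the nonzero multiples of the elements of $\Sigma$. Define
\[
m=\frac{v^\perp\cdot\xi}{v\cdot\xi},\qquad r=\frac{\{H,v\cdot\xi\}}{v\cdot\xi}.
\]
Direct computation shows that on $\Sigma$,
\begin{equation}\label{rays}
m^2=K,\qquad \dot\varphi=q^2-c^2\ge0,\qquad \{G_0,f\}=2\rho c^{-2}(v\cdot\xi)\dot f .
\end{equation}
Over a sonic point we have $\xi=v$, $\dot x=0$ and $\dot\xi=-\nabla(q-c)=-\frac{\gamma+1}2\nabla q$. Hence
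\begin{equation}\label{sonic}
m=0,\qquad r=-\tfrac{\gamma+1}2\p_\parallel q,\qquad \dot m=-\tfrac{\gamma+1}2\p_\perp q
\qquad\text{over }\{q=1\}.
\end{equation}

Let $d$ be a smooth function on $\overline\cK$ that vanishes on $\p\cK$ and is positive elsewhere. Set $u=d\,\p_\perp q$. For $\lambda_1,\lambda_2\ge0$, define on $\cN$ the vector field
\begin{equation}\label{X}
X=e^{-\lambda_2\varphi}\Big(\cosh(\lambda_1u\sqrt K)\,v+\frac{\sinh(\lambda_1u\sqrt K)}{\sqrt K}\,v^\perp\Big).
\end{equation}
Its coefficients are entire functions of $K$, so $X$ is smooth and real. It is tangent to $\p\cK$. We also write $X$ for the operator $X\cdot\nabla$.

In the frame $(v/q,v^\perp/q)$ one has $G_0=\rho(K\xi_\parallel^2-\xi_\perp^2)$. The identity $\cosh^2-\sinh^2=1$ therefore shows that
\begin{equation}\label{nonchar}
G_0(\xi)\ne0\quad\text{whenever }\xi\ne0\text{ and }X\cdot\xi=0 .
\end{equation}
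Near $\Sigma$, the function $X\cdot\xi$ differs from $e^{\lambda_1um-\lambda_2\varphi}\,v\cdot\xi$ by a smooth multiple of $K-m^2$, and hence of $H$. So on $\Sigma$,
\begin{equation}\label{Theta}
\Theta_X:=2k\frac{\{H,X\cdot\xi\}}{X\cdot\xi}+r
=(2k+1)r+2k\lambda_1\{H,um\}-2k\lambda_2(q^2-c^2).
\end{equation}
This will be the growth rate of the energy of $X^k\phi$ along the rays.

\begin{lemma}\label{escape}
{\bf (Choice of the commuting field)} Let $\cS_1\subset\cS$ be compact. Suppose that $(2k+1)r<2\mu$ at every sonic point of $\cS_1\cap\p\cK$. Then $\lambda_1,\lambda_2$ can be chosen so that $\Theta_X<2\mu$ on the part of $\Sigma$ over $\cS_1$.
\end{lemma}

\begin{proof}
Over a sonic point, \eqref{sonic} and \eqref{Theta} give
\[
\Theta_X=(2k+1)r-k(\gamma+1)\lambda_1d\,(\p_\perp q)^2 .
\]
At sonic points of $\cS_1$ near $\p\cK$, this is less than $2\mu$ for every $\lambda_1\ge0$. At the other sonic points of $\cS_1$, it is less than $2\mu$ for large $\lambda_1$, by (T2). Fix such a $\lambda_1$ and take $\lambda_2=0$. Then $\Theta_X<2\mu$ over a neighbourhood of the sonic part of $\cS_1$. On the rest of $\cS_1$, the function $q^2-c^2$ has a positive lower bound. It remains to take $\lambda_2$ large.
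\end{proof}

Let $\cP$ be the set of sonic points of $\p\cK$ at which $r=a$. Sonic points of $\p\cK$ with $r\ge a/2$ are isolated, so there are finitely many. Thus $\cP$ is finite, and there is $a_1\in(0,a)$ such that $r\le a_1$ at all other sonic points of $\p\cK$.

\begin{lemma}\label{cut}
{\bf (A monotone cutoff)} For every neighbourhood $\cN_1\subset\cN$ of $\cP$, there is $\chi_+\in C_0^\infty(\cN_1)$ such that $0\le\chi_+\le1$, $\chi_+=1$ near $\cP$, and $\dot\chi_+\ge0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $P\in\cP$. Let $y_1$ be arc length from $P$ in the direction of the flow, and let $y_2\ge0$ be the distance to $\p\cK$. Since $\curl v=0$, on the boundary $\p_{y_2}q$ equals $-q$ times the curvature. By convexity and (T2), $\p_{y_2}q(P)<0$. Also $\p_{y_1}q(P)<0$.

Taylor's formula now shows that $y_1\le-c_0|y|$ on $\cS$ near $P$. Since $\varphi-\varphi(P)=y_1+O(|y|^2)$, the function $\varphi|_\cS$ has a strict local maximum at $P$.

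Choose a cutoff $\zeta_P$ supported in a small neighbourhood of $P$ and equal to $1$ near $P$. Choose a nondecreasing $\vartheta$ with $\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$. Put
\[
\chi_+=\sum_{P\in\cP}\zeta_P\,\vartheta\big(\lambda(\varphi-\varphi(P))\big).
\]
For large $\lambda$, the factor $\vartheta$ vanishes on $\cS\cap\supp\nabla\zeta_P$. Then $\dot\chi_+\ge0$ by \eqref{rays}.
\end{proof}

\section{Growth rates of the higher order energies}\label{s3}

Fix $k_0\ge3$ so large that
\begin{equation}\label{k0}
2ka\ge C_0+1\quad\text{and}\quad 2ka>(2k+1)a_1\qquad\text{for all }k\ge k_0 .
\end{equation}
In this section $k\ge k_0$. For $0\le\chi\in C_0^\infty(\cN)$ and $X$ as in \eqref{X}, write
\[
I[\chi,X]=\int_\cK\chi\,e[X^k\phi]\,dx .
\]

We first turn an inequality along the rays into an energy inequality.

\begin{lemma}\label{transport}
{\bf (Differential inequality for $I[\chi,X]$)} Suppose that, for one choice of sign,
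\[
\pm\big(\dot\chi+\chi(\Theta_X-2\mu)\big)\ge0\quad\text{on }\Sigma .
\]
Then for every $\eta>0$ there is a function $b(t)$, with $|b|\le C_\eta(E_kE_{k-1})^{1/2}$, such that $I=I[\chi,X]$ satisfies
\[
\pm(I'-2\mu I)\ge b'-\eta E_k-C_\eta(F_k+\delta E_k).
\]
\end{lemma}

\begin{proof}
Put $\psi=X^k\phi$. All integrals below are over a fixed compact subset of $\cN$. Call a term \emph{negligible} if it is $O((E_kF_k)^{1/2}+\delta E_k)$. Note that $\|\psi\|^2\ls E_{k-1}$ and $\|\p_t\psi\|^2\ls F_k\ls E_k$.

\emph{Step 1. The equation for $\psi$.} By \eqref{nonchar}, there are a smooth vector field $B$ and a smooth function $\beta$ such that
\begin{equation}\label{divide}
\{G_0,X\cdot\xi\}=(B\cdot\xi)(X\cdot\xi)+\beta G_0 .
\end{equation}
The principal part of $[L,X]$ has symbol $\{G,X\cdot\xi\}$. Hence $[L,X]=(B\cdot\nabla)X+\beta L$, up to first order terms and second order terms containing $\p_t$. Moreover, $[L,X^k]-k[L,X]X^{k-1}$ has order at most $k$ and annihilates constants. Lemma \ref{basic}(ii) gives
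\begin{equation}\label{psi}
\tilde L\psi=kB\cdot\nabla\psi+O_{L^2}(F_k^{1/2}+\delta E_k^{1/2}).
\end{equation}

\emph{Step 2. The boundary term.} On $\p\cK\cap\cN$, the field $X$ is tangent and nonzero. Induction from $\p_n\phi=0$ gives $\p_n\psi=\sum_{j=1}^k\beta_jX^j\phi$ there, with smooth $\beta_j$. Also $\tilde D\psi=\p_t\psi+\tilde\beta X\psi$, with $\tilde\beta$ bounded in $C^1$. So the boundary term in \eqref{mult} is a sum of integrals
\[
\int_{\p\cK}f\,X^j\phi\,X^{k+1}\phi\quad\text{and}\quad\int_{\p\cK}f\,X^j\phi\,X(\p_tX^{k-1}\phi),\qquad1\le j\le k,
\]
with $f$ bounded in $C^1$.

In the first integral, integrate by parts once. For $j=k$, use $\psi X\psi=\frac12X(\psi^2)$. The trace inequality bounds the result by $C(E_kE_{k-1})^{1/2}$. The second integral is a pairing of $H^{1/2}(\p\cK)$ with $H^{-1/2}(\p\cK)$. It is at most $C\|X^j\phi\|_{H^1}\|\p_tX^{k-1}\phi\|_{H^1}\ls(E_kF_k)^{1/2}$. Both are negligible.

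\emph{Step 3. The interior terms.} By \eqref{mult} and \eqref{psi}, $I'-2\mu I$ equals $\int Q(x,\nabla\psi)\,dx$ up to negligible terms, where
\[
Q=k\chi(B\cdot\xi)(v\cdot\xi)+\tfrac12\{G_0,\chi v\cdot\xi\}-\tfrac12\dive(\chi v)G_0-\mu\chi\rho\big(c^{-2}(v\cdot\xi)^2+|\xi|^2\big).
\]
By \eqref{rays} and \eqref{divide},
\[
Q=\rho c^{-2}(v\cdot\xi)^2\big(\dot\chi+\chi(\Theta_X-2\mu)\big)\quad\text{on }\Sigma .
\]
Thus $\pm Q+\eta|\xi|^2$ is positive on the nonzero null covectors of $G_0$.

Finsler's lemma \cite{Fin} states that a quadratic form which is positive on the nonzero null vectors of another becomes positive definite after adding a suitable multiple of that other form. Apply it at each $x$ and use a partition of unity. We obtain $\alpha\in C_0^\infty(\cN)$, depending on $\eta$, such that
\[
\pm Q\ge\alpha G_0-\eta|\xi|^2\quad\text{for all }(x,\xi).
\]

\emph{Step 4. The term $\alpha G_0$.} Multiply $\tilde L\psi$ by $\alpha\psi$ and integrate. With $b=\int\alpha\psi\,\tilde G^{0\beta}\p_\beta\psi$, we get
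\[
\int_\cK\alpha\tilde G(\p\psi)=b'-\int_\cK\psi\big(\alpha\tilde L\psi+\tilde G^{j\beta}\p_j\alpha\,\p_\beta\psi\big)-\int_{\p\cK}\alpha\tilde\rho\,\psi\,\p_n\psi .
\]
The last two integrals are $O((E_kE_{k-1})^{1/2})$. The left side equals $\int\alpha G_0(\nabla\psi)$ up to negligible terms. Young's inequality and a renaming of $\eta$ complete the proof.
\end{proof}

Secondly, we show that the energies $I$ control all derivatives.

\begin{lemma}\label{coercive}
{\bf (Recovery of $E_k$)} Let $(\chi_i,X_i)$ be finitely many pairs with $\sum_i\chi_i>0$ on $\cS$. For small $\delta$,
\[
E_k\ls\sum_iI[\chi_i,X_i]+F_k .
\]
\end{lemma}

\begin{proof}
Only the spatial derivatives $\nabla^{k+1}\phi$ need to be estimated. Let $L_0=G^{ij}\p^2_{ij}$. By Lemma \ref{basic}(ii), $\|L_0\phi\|_{H^{k-1}}^2\ls F_k+\delta^2E_k$.

By \eqref{nonchar}, the linear form $X_i\cdot\xi$ does not divide $G_0$. So the $k+2$ polynomials
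\[
\xi_1(X_i\cdot\xi)^k,\qquad\xi_2(X_i\cdot\xi)^k,\qquad\xi^\alpha G_0\quad(|\alpha|=k-1)
\]
form a basis of the homogeneous polynomials of degree $k+1$. On a neighbourhood of $\cS$, each $\nabla^{k+1}\phi$ is therefore a bounded combination of $\nabla X_i^k\phi$, $\nabla^{k-1}L_0\phi$ and lower order derivatives. Here $i$ can be chosen locally so that $\chi_i$ has a positive lower bound.

Outside any neighbourhood of $\cS$, the operator $L_0$ is uniformly elliptic, and its conormal derivative is a multiple of $\p_n$. Apply the local interior and boundary elliptic estimates to $\phi$ minus a constant, and sum over a locally finite cover. Finally, absorb $\delta^2E_k$.
\end{proof}

We can now prove the upper bound.

\begin{lemma}\label{upper}
{\bf (Upper bound for $E_k$)} Let $2\mu>(2k+1)a$. For small $\delta$,
\[
E_k(t)\le Ce^{2\mu t}E_k(0),\qquad0\le t\le T .
\]
\end{lemma}

\begin{proof}
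By Lemma \ref{basic}(iii), we may assume $t=T\ge1$. Choose $\mu_1<\mu$ with $2\mu_1>(2k+1)a$. Lemma \ref{escape} gives $X$ with $\Theta_X<2\mu_1$ on $\Sigma$. Take $\chi=1$ near $\cS$.

Apply Lemma \ref{transport} with the minus sign and with $\mu_1$, and set $\cJ=-I-b$. Then
\[
\cJ'-2\mu\cJ\ge2(\mu-\mu_1)I+2\mu b-\eta E_k-C_\eta(F_k+\delta E_k).
\]
Use Lemma \ref{coercive}, and choose first $\eta$ and then $\delta$ small. This gives
\begin{equation}\label{Jineq}
\cJ'-2\mu\cJ\ge c_0E_k-CF_k .
\end{equation}
Integrate against $e^{-2\mu t}$. Lemma \ref{slow} and $\cJ\le|b|$ yield
\[
\int_0^Te^{-2\mu t}E_k\,dt\le CE_k(0)+Ce^{-2\mu T}(E_kE_{k-1})^{1/2}(T).
\]
By Lemma \ref{basic}(iii), the left side is at least $c_0e^{-2\mu T}E_k(T)$. By Lemma \ref{basic}(i), $(E_kE_{k-1})^{1/2}\le\eta_1E_k+C_{\eta_1}E_0$ for every $\eta_1>0$. Finally, $e^{-2\mu T}E_0(T)\ls E_0(0)$ by Lemma \ref{basic}(iv) and \eqref{k0}. Taking $\eta_1$ small proves the lemma.
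\end{proof}

The last lemma restricts the initial data of any solution that grows more slowly.

\begin{lemma}\label{lower}
{\bf (Estimate below the critical rate)} Let $2ka<2\mu<(2k+1)a$. There are pairs $(\chi_\pm,X_\pm)$, with $X_+=v$ and with $\chi_+=1$ and $\chi_-=0$ near $\cP$, such that the following holds. Write $I_\pm=I[\chi_\pm,X_\pm]$. For small $\delta$ and $T\ge1$,
\begin{equation}\label{key}
I_+(0)+\int_0^Te^{-2\mu t}E_k\,dt\le C\Big(I_-(0)+R_k(0)+(E_kE_{k-1})^{1/2}(0)+e^{-2\mu T}E_k(T)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{k0}, we can choose $\mu_\pm$ with
\[
(2k+1)a_1<2\mu_-<2\mu<2\mu_+<(2k+1)a .
\]
For $X_+=v$ we have $\Theta_{X_+}=(2k+1)r$. This exceeds $2\mu_+$ over a neighbourhood $\cN_1$ of $\cP$. Take $\chi_+$ from Lemma \ref{cut}.

Put $\chi_-=\zeta-\chi_+$, where $0\le\zeta\in C_0^\infty(\cN)$ equals $1$ near $\cS\cup\supp\chi_+$. Then $\dot\chi_-\le0$ on $\Sigma$. The compact set $\cS\cap\supp\chi_-$ misses $\cP$. So Lemma \ref{escape} gives $X_-$ with $\Theta_{X_-}<2\mu_-$ over this set.

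Lemma \ref{transport} now applies with the plus sign to $(\chi_+,X_+,\mu_+)$, and with the minus sign to $(\chi_-,X_-,\mu_-)$. Let $b$ be the sum of the two resulting functions, and set $\cJ=I_+-I_--b$. Then
\[
\cJ'-2\mu\cJ\ge2(\mu_+-\mu)I_++2(\mu-\mu_-)I_-+2\mu b-2\eta E_k-C_\eta(F_k+\delta E_k).
\]
Since $\chi_++\chi_-=1$ on $\cS$, Lemma \ref{coercive} again gives \eqref{Jineq}. Integrate against $e^{-2\mu t}$, and use Lemma \ref{slow} and $|\cJ|\ls E_k$. This proves \eqref{key}.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s4}

Fix $k=k_0$. For $2ka<2\mu<(2k+1)a$, let $\cV_\mu$ be the space of data for which the solution $w$ of \eqref{lin} satisfies
\[
\int_0^\infty e^{-2\mu t}E_k[w]\,dt<\infty .
\]

\begin{lemma}\label{thin}
The subspace $\cV_\mu$ is thin.
\end{lemma}

\begin{proof}
For data in $\cV_\mu$, let $T\to\infty$ in \eqref{key} along a sequence on which the last term tends to $0$. This gives
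\begin{equation}\label{rigid}
I_+(0)+\int_0^\infty e^{-2\mu t}E_k\,dt\le C_*\big(I_-(0)+R_k(0)+(E_kE_{k-1})^{1/2}(0)\big).
\end{equation}
The right side is $O(E_k(0))$. So $\cV_\mu$ is closed for the $H^{k+1}\times H^k$ norm, by Lemma \ref{basic}(iii) and Fatou's lemma.

Let $\eta>0$. Choose a disc $\mathcal D\Subset\cK$ near a point of $\cP$, on which $\chi_+=1$, $\chi_-=0$ and $|K|\le\eta$. Let $A$ range over the $L^2$ unit sphere of any finite dimensional subspace of $C_0^\infty(\mathcal D)$. Take the data $(A\cos\omega\varphi,0)$ with $\omega$ large. The equation gives
\[
\p_t^jw(0)=\omega^jc_j(x)A\cos(\omega\varphi+j\pi/2)+O(\omega^{j-1}),
\]
and this expansion may be differentiated in $x$. Here $c_0=1$, $c_1=0$, and
\[
c_{j+2}+2q^2c_{j+1}+c^2q^2Kc_j=0 .
\]
Hence $|c_j|\ls\eta$ on $\mathcal D$ for $1\le j\le k+1$. It follows that
\[
I_+(0)\gtrsim\omega^{2k+2},\qquad I_-(0)=0,\qquad R_k(0)\le C\eta^2\omega^{2k+2}+o(\omega^{2k+2}),
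\]
with constants independent of $\eta$. Also $(E_kE_{k-1})^{1/2}(0)=o(\omega^{2k+2})$.

For small $\eta$ and large $\omega$, all these data violate \eqref{rigid}. So there are subspaces of arbitrarily large dimension that meet $\cV_\mu$ only at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $E_0[w]\ls e^{2\lambda t}$. By Lemma \ref{upper} at order $2k$, we have $E_{2k}[w]\ls e^{((4k+1)a+2\eta)t}$ for every $\eta>0$. Therefore
\[
E_k[w]\ls E_0^{1/2}E_{2k}^{1/2}\ls e^{(2ka+a/2+\lambda+\eta)t}.
\]
Since $\lambda<a/2$, we can choose $\eta$, and then $\mu$ with $2ka<2\mu<(2k+1)a$, so that this rate is less than $2\mu$. The choice depends only on $\lambda$. The data thus belong to $\cV_\mu$, which is thin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemma \ref{basic}(iii) and the Sobolev embedding give $|\p\phi|+|\p^2\phi|\le C\ve e^{Ct}$ as long as \eqref{small} holds. The lower bound in \eqref{time} follows by continuity.

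For the upper bound, set $2\mu=(2k+0.95)a$ and $\cV=\cV_\mu$. Fix $\delta$ so small that Lemma \ref{lower} holds with this $\mu$, and Lemma \ref{upper} holds at order $2k$ with the rate $(4k+1.1)a$.

Suppose that $T_\ve(\delta)>T:=\frac3a\ln\frac1\ve$ along a sequence $\ve\to0$. By \eqref{small} and finite speed of propagation, $E_0(T)\ls T^2$. By Lemma \ref{upper}, $E_{2k}(T)\ls\ve^2e^{(4k+1.1)aT}$. Interpolation gives
\[
e^{-2\mu T}E_k(T)\ls\ve\,T\,e^{-0.4aT}=\ve^{2.2}\,T=o(\ve^2).
\]
So \eqref{key} yields
\[
\int_0^Te^{-2\mu t}E_k[\phi]\,dt\le C\ve^2,
\]
with $C$ independent of $\ve$.

On every fixed time interval, Lemma \ref{basic} and \eqref{quasi} give $E_{k+1}[\phi]=O(\ve^2)$ and $\|L\phi\|=O(\ve^2)$. By the linear energy estimate and interpolation, $\phi/\ve$ converges there to the solution $w$ of \eqref{lin} in the norm $E_k^{1/2}$. Hence $\int_0^\infty e^{-2\mu t}E_k[w]\,dt<\infty$, that is, $(\phi_0,\phi_1)\in\cV$. This proves the upper bound for all other data.
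\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{s5}

We treat one local maximum $P$ of $q|_{\p\cK_\kappa}$. If there are several, add the functionals constructed below, whose supports are disjoint.

\subsection{Construction of the multiplier}

Near $P$ we use as coordinates the potential $s$, with $s(P)=0$, and the stream function $y\ge0$, which vanishes on the boundary. Then $dx=ds\,dy/(\rho q^2)$. The Lagrangian density becomes
\begin{equation}\label{lag}
\mathcal L=\frac{\Lambda}{\rho q^2}=\frac12\mathsf G+O(|\p\phi|^3),\qquad
\mathsf G=A_0\phi_t^2+2A_1\phi_t\phi_s+K\phi_s^2-\rho^2\phi_y^2 .
\end{equation}
The coefficients $A_0=(cq)^{-2}$, $A_1=c^{-2}$ and $\rho$ are smooth functions of $K$, equal to $1$ at $K=0$.

Fix a small $r_0$, independent of $\kappa$, and let
\[
\cB=\{|s|<r_0,\ 0\le y<r_0\},\qquad \cB'=\{|s|<r_0/2,\ 0\le y<r_0/2\}.
\]
Put $K_0=K(0,0)$. Then $K_0>0$, and $K_0\to0$ as $\kappa\to0$. The hypotheses give, on $\cB$ and uniformly in small $\kappa$,
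\begin{equation}\label{K}
K_0-K\approx s^2+y,\qquad -K_y\approx1,\qquad -sK_s(s,0)\approx s^2,\qquad K_s=K_s(s,0)+O(y).
\end{equation}
Outside $\cB'$ the flow is uniformly subsonic.

Let $\zeta$ be a cutoff with $0\le\zeta\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Choose an odd function $\beta\in C_0^\infty(\R)$ such that
\[
\beta\ge0\ \text{on }[0,\infty),\quad \beta'=1\ \text{on }[0,1],\quad
0\le\beta'\le1\ \text{on }[1,2],\quad |\beta'|\le\tfrac14\ \text{on }[2,\infty).
\]
We choose first $\sigma$, then $l$, and then $K_0$, each sufficiently small in terms of the previous ones. Implicit constants do not depend on these three parameters. Define
\[
f=(1+l)\,l\,\beta(s/l)\,\zeta(y/\sigma^2),\qquad
h=\sigma y\,\zeta(s/r_0)\zeta(y/r_0),\qquad \alpha=\tfrac12h_y ,
\]
and
\[
Z=f(\p_t+\p_s)+h\p_y,\qquad \mathcal W=lK_0+s^2+\sigma y .
\]
The field $Z$ is tangent to the boundary. The function $f$ is supported in $\cB'$, and $\alpha$ is constant on $\cB'$.

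\begin{lemma}\label{positive}
{\bf (Positivity in the direction of the flow)} On $\cB'$,
\[
\Gamma:=(f_s-1)K-fK_s-hK_y\gtrsim\mathcal W,\qquad (f_sK)^2+(ZK)^2+f_y^2\ls\sigma\mathcal W .
\]
\end{lemma}

\begin{proof}
Since $|f|\ls l$ and $sf\ge0$, \eqref{K} gives $-fK_s-hK_y\gtrsim sf+\sigma y$.

If $|s|\le l$ and $y\le\sigma^2/2$, then $sf\ge s^2$ and $(f_s-1)K=lK\ge lK_0-Cl(s^2+y)$. The first claim follows in this region.

In the rest of $\cB'$ we have $-K\approx s^2+y$ and $lK_0\le s^2+\sigma y$. As $f_s\le1+l$, we also have $(f_s-1)K\ge-Cl(s^2+y)$. It remains to find a positive multiple of $s^2$ in $\Gamma$. There are three cases.
\begin{itemize}
\item If $|s|\ge2l$, then $f_s\le\frac12$, so $(f_s-1)K\gtrsim s^2$.
\item If $|s|\le2l$ and $y\le\sigma^2/2$, then $sf\ge s^2/2$.
\item If $|s|\le2l$ and $y\ge\sigma^2/2$, then $\sigma y\ge s^2$.
\end{itemize}
This proves the first claim.

On $\supp f$ we have $|s|\ls l$ and $y\le\sigma^2$. So $(f_sK)^2\ls K_0^2+l^2s^2+\sigma^2y\ls\sigma\mathcal W$. Next, $(ZK)^2\ls l^2(s^2+y^2)+\sigma^2y^2\ls\sigma\mathcal W$. Finally, $f_y^2\ls l^2\sigma^{-4}$, and $f_y$ vanishes unless $\mathcal W\ge\sigma^3/2$.
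\end{proof}

\subsection{The nonlinear multiplier identity}

Let $\bar\phi(t)$ be the mean of $\phi$ over the connected set $\cB\setminus\cB'$. Write $\mathcal L^\mu=\p\mathcal L/\p\phi_\mu$ for $\mu\in\{t,s,y\}$, and define
\[
J=\int_\cB\Big(\mathcal L^t\big(Z\phi+\alpha(\phi-\bar\phi)\big)-f\mathcal L\Big)ds\,dy .
\]
By Poincar\'e's inequality, $|J|\ls\|\p\phi\|^2_{L^2(\cB)}$.

\begin{lemma}\label{mono}
{\bf (Estimate of $J'+\cE$)} There are $\delta,c_\kappa>0$ such that every smooth solution with $|\p\phi|\le\delta$ satisfies
\[
J'+\cE\ge c_\kappa\|\p\phi\|^2 .
\]
\end{lemma}

\begin{proof}
The equation is $\p_\mu\mathcal L^\mu=0$, and $\mathcal L^y=h=0$ on $y=0$. Integration by parts gives the exact identity
\begin{equation}\label{noether}
\begin{split}
J'={}&\int_\cB\Big(\mathcal L^\mu\,\p_\mu Z^\nu\,\phi_\nu-(f_s+h_y)\mathcal L-Z\mathcal L+\alpha\mathcal L^\mu\phi_\mu\Big)\\
&+\int_\cB(\phi-\bar\phi)\mathcal L^\mu\p_\mu\alpha-\bar\phi'\int_\cB\alpha\mathcal L^t .
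\end{split}
\end{equation}
In $Z\mathcal L$, only the explicit dependence on $(s,y)$ is differentiated. No second derivative of $\phi$ occurs. Replacing $\mathcal L$ by $\frac12\mathsf G$, and $\cE$ by its quadratic part, therefore causes an error $O(\delta\|\p\phi\|^2)$.

After this replacement, add the density of $\cE$ to the first integrand in \eqref{noether}. On $\cB'$, where $h=\sigma y$, twice the sum equals
\begin{align*}
&\big(A_0+f_s(2A_1-A_0)\big)\phi_t^2+(1+f_s-2\sigma)\rho^2\phi_y^2+\Gamma\phi_s^2\\
&\qquad+2f_sK\phi_t\phi_s-2\rho^2f_y\phi_y(\phi_t+\phi_s)+O(|ZK|)\big(\phi_t^2+|\phi_t\phi_s|+\phi_y^2\big).
\end{align*}
Since $f_s\ge-(1+l)/4$, the first two coefficients are at least $\frac12$. By Lemma \ref{positive}, the whole expression is $\gtrsim\phi_t^2+\phi_y^2+\mathcal W\phi_s^2$.

Outside $\cB'$ the energy density is coercive, $f$ vanishes, and the terms containing $h$ are $O(\sigma|\p\phi|^2)$. So the first integral in \eqref{noether} and $\cE$ together contribute at least $c_0\mathcal M^2$, where
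\[
\mathcal M^2=\int_{\cB'}\big(\phi_t^2+\phi_y^2+\mathcal W\phi_s^2\big)+\int_{\cK_\kappa\setminus\cB'}|\p\phi|^2 .
\]

It remains to treat the second line of \eqref{noether}. The gradient of $\alpha$ is $O(\sigma)$ and vanishes on $\cB'$. By Poincar\'e's inequality on $\cB\setminus\cB'$, the first term is $O(\sigma\mathcal M^2)$. For the second term, $|\bar\phi'|\ls\mathcal M$ and
\[
\int_\cB\alpha(A_0\phi_t+A_1\phi_s)=\int_\cB\big(\alpha A_0\phi_t+\alpha(A_1-1)\phi_s-\alpha_s(\phi-\bar\phi)\big).
\]
Since $|A_1-1|\ls|K|\ls\sigma^{-1/2}\mathcal W^{1/2}$, the right side is $O(\sigma^{1/2}\mathcal M)$.

Both terms are absorbed for small $\sigma$. Hence
\[
J'+\cE\ge\tfrac12c_0\mathcal M^2-C\delta\|\p\phi\|^2 .
\]
As $\mathcal M^2\gtrsim lK_0\|\p\phi\|^2$, it suffices to take $\delta$ small compared with $lK_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The energy $\cE$ is constant and negative. Lemma \ref{mono} and the bound for $J$ give, for some $c_\kappa>0$,
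\[
J'\ge|\cE|+c_\kappa|J|,\qquad |J|\le C\delta^2\qquad\text{on }[0,T].
\]
Therefore
\[
T\le\int_{-C\delta^2}^{C\delta^2}\frac{dJ}{|\cE|+c_\kappa|J|}\le C_\kappa\ln(2+|\cE|^{-1}).\qedhere
\]
\end{proof}

\end{document}
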